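# The class λ_g has unbounded complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for fixed $k$ and all large $g$, the top Hodge class $\lambda_g$ on $\overline M_{g,n}$ is not a polynomial in classes of degree at most $k$. This settles Conjectures A and B of Molcho, Pandharipande and Schmitt. We also construct a socle evaluation for the moduli space of irreducible stable curves, which proves a conjecture of Janda and Wang.

## 1. Introduction

We work over $\mathbb C$, and degrees and dimensions are complex. Let $S_k(\overline M_{g,n})\subset H^*(\overline M_{g,n},\mathbb C)$ be the subalgebra generated by all $H^i$ with $i\le 2k$. The generators need not be tautological or algebraic. Let $\mathrm{CH}^*_{\le k}$ be the subalgebra of the Chow ring generated in degrees at most $k$. The cycle map sends it into $S_k$.

**Previous results.** The zero section of the universal abelian variety has class $\Theta^g/g!$. In torus rank at most one it is still a polynomial in classes of degrees 1 and 2 ([GZ], with the proof completed in [BFIM]). Over the full compactification, its class $\overline Z_g$ pulls back to $(-1)^g\lambda_g$ on $\overline M_g$.

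Using computer calculations in genus at most 5, Molcho, Pandharipande and Schmitt [MPS] proved that $\lambda_g\notin \mathrm{CH}^*_{\le1}(\overline M_g)$ for $g\ge3$, and that $\lambda_g\notin \mathrm{CH}^*_{\le2}(\overline M_g)$ for $g\ge7$. They made two conjectures.

* **Conjecture A.** The classes $\overline Z_g$ cannot be written in terms of classes of uniformly bounded degree.
* **Conjecture B.** For fixed $k$, $\lambda_g\in \mathrm{CH}^*_{\le k}(\overline M_g)$ for only finitely many $g$.

Conjecture B implies Conjecture A. I know of no earlier proof for any $k\ge3$.

**Theorem 1.** For every $k$ there is $g_0(k)$ such that
$$\lambda_j\notin S_k(\overline M_{g,n})\qquad\text{for all } g\ge j\ge g_0(k)\text{ and } n\ge0 .$$
For $g\ge g_0(k)$, no double ramification cycle $\mathrm{DR}_g(A)$ lies in $S_k(\overline M_{g,n})$. In particular, Conjectures A and B hold.

The proof gives no explicit value of $g_0(k)$.

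Let $M^{\rm irr}_{g,n}\subset\overline M_{g,n}$ be the locus of irreducible curves. The *bouquet class* is the push-forward of $1$ under the gluing map $\overline M_{0,n+2g}\to\overline M_{g,n}$.

**Theorem 2.** The bouquet class is nonzero on $M^{\rm irr}_{g,n}$, and $R^g(M^{\rm irr}_{g,n})\cong\mathbb Q$.

This proves [JW2, Conjecture 3], which predicts that no topological recursion relation expresses the bouquet class through graphs with at least two vertices.

**Method.** One step parallels a computation of Janda and Wang [JW1]: multiply Pixton's formula for $\lambda_g$ by a class that kills all but the simplest graphs, so that only Bernoulli numbers remain. They use $\lambda_{g-1}$ to isolate circular graphs. In §2 we construct a class that isolates one-vertex graphs. The resulting values of $\lambda_g$ have a generating function with poles.

If Theorem 1 failed, $\lambda_g$ would be approximated, over a valued field, by the exponential of a class of degree at most $k$ (§3). Sections 4 and 5 determine the shape of the leading term of that class. In §6 the resulting generating functions turn out to satisfy an impossible identity.

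We use freely the formulas for products and pull-backs of decorated strata [GP, Appendix A]. The $\kappa$ classes are those of Arbarello and Cornalba.

## 2. Integration on irreducible curves

Let $\mathbb E$ be the Hodge bundle, and let $\mathbb V=\pi_*\omega_\pi^{2}(\sum p_i)$ be the logarithmic cotangent bundle of $\overline M_{g,n}$. Put
$$\Omega_{g,n}=\frac{c(\mathbb V)}{1+2\lambda_1+4\lambda_2+\dots+2^g\lambda_g},\qquad 
\varepsilon_{g,n}=\frac{[\Omega_{g,n}]_{2g-3+n}}{(2g-3+n)!}.$$
Related classes and vanishing statements occur in [GKL, KN].

**Lemma 3.**

(a) $\Omega_{g,n}$ vanishes in degrees above $2g-3+n$.

(b) $\varepsilon_{g,n}$ pulls back to $\varepsilon_{g-1,n+2}$ under $\xi:\overline M_{g-1,n+2}\to\overline M_{g,n}$. It pulls back to zero under the gluing map of any graph with at least two vertices.

(c) $\psi_{n+1}\,\pi^*\varepsilon_{g,n}=(2g-2+n)\,\varepsilon_{g,n+1}$, and $\int\varepsilon_{0,n}=1$.

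*Proof.* (a) This is clear for $g=0$. For $g>0$, let $\mathbb P(\mathbb E)$ be the bundle of lines in $\mathbb E$, and let $\zeta=c_1(\mathcal O(1))$. A nonzero differential on a reduced curve has nonzero square. Hence squaring embeds $\mathcal O(-2)$ as a subbundle of $\mathbb V$, and $c(\mathbb V)/(1-2\zeta)$ vanishes in degrees at least $3g-3+n$. Its push-forward to $\overline M_{g,n}$ is $2^{g-1}\Omega_{g,n}$, and push-forward lowers degrees by $g-1$.

(b) Under gluing, $\mathbb V$ and $\mathbb E$ are sums of the vertex bundles, up to trivial factors. So $\Omega$ pulls back to the product of the vertex classes. By (a), for a graph with $r$ vertices this product vanishes in degrees above $2g-2+n-r$.

(c) The logarithmic cotangent sequence gives $\Omega_{g,n+1}=(1+\psi_{n+1})\pi^*\Omega_{g,n}$. Take the degree $2g-2+n$ part and use (a). The integral follows from the dilaton equation. ∎

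By (b) and [D, Proposition 8.2.7], $\varepsilon_{g,n}$ restricts to zero on the locus of reducible curves. Thus its Poincaré dual comes from $H_{2g}(M^{\rm irr}_{g,n})$. We fix such a homology class, call it $\varepsilon_{g,n}$ too, and write $\langle a\rangle=\int a\,\varepsilon_{g,n}$.

*Proof of Theorem 2.* By Lemma 3, the bouquet class has value $1$. By Theorem ⋆ of [GV], every tautological class of degree $g$ is supported on curves with a component of geometric genus zero. In $M^{\rm irr}_{g,n}$ these form the irreducible bouquet stratum, which has codimension $g$. ∎

Put $\nu_a=1/(8^a(2a+1)!!)$. We use the following result of Janda and Wang [JW2, Theorem 1]: if $\sum a_i=g$, then $\prod\psi_i^{a_i}$ equals $\prod\nu_{a_i}$ times the bouquet class, plus decorated strata with at least two vertices. Hence
$$\Big\langle\prod\psi_i^{a_i}\Big\rangle=\prod\nu_{a_i}\qquad\Big(\sum a_i=g\Big).\tag{1}$$

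For a power series $F$ in some $\psi$ variables, let $\nu[F](u)$ be obtained by replacing each $\psi_i^a$ by $\nu_au^a$. Let $t=\sum_{j\ge1}t_j\psi^j$ be a polynomial, and let $f(\psi,\psi')$ be a symmetric polynomial divisible by $\psi+\psi'$. Set
$$\kappa(t)=\sum t_j\kappa_j,\qquad D(f)=\tfrac12\,\xi_*\frac{f}{-\psi-\psi'},$$
$$N=\nu[e^{-t}],\qquad L=\frac u2\,\nu\Big[\frac{1-e^{f}}{\psi+\psi'}\Big].$$

**Lemma 4.** On $\overline M_{g,n}$,
$$\big\langle e^{\kappa(t)+D(f)}F(\psi_1,\dots,\psi_n)\big\rangle=[u^g]\;e^{L}N^{2-2g-n}\,\nu[F],\tag{2}$$
$$\langle\lambda_g\rangle=[z^g]\,\Lambda(z),\qquad \Lambda(z)=\frac{z/8}{\sin^2\sqrt{z/8}} .\tag{3}$$

*Proof.* Modulo reducible strata, $e^{D(f)}$ is a sum over one-vertex graphs. The graph with $j$ loops has weight $1/(2^jj!)$ and a factor $(1-e^f)/(\psi+\psi')$ on each loop. We also have the standard formula
$$e^{\kappa(t)}=\sum_r\frac1{r!}\,\pi_{r*}\prod_{i=1}^r\psi_{n+i}\big(1-e^{-t(\psi_{n+i})}\big).$$
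Apply Lemma 3 and (1). The loops contribute $e^L$. The extra points contribute $\sum_r\binom{2g-3+n+r}{r}(1-N)^r=N^{2-2g-n}$. This proves (2).

In Pixton's formula for $\lambda_g$ [JPPZ], only one-vertex graphs survive, and the weightings of their loops are independent. By Faulhaber's formula, as in [JW1], each loop carries
$$\sum_{i\ge1}\frac{|B_{2i}|}{2^i\,i!}(\psi+\psi')^{i-1}.$$
Since $\nu[(\psi+\psi')^{i-1}]=2(i-1)!\,u^{i-1}/(2i)!$, the generating function is
$$\exp\sum_{i\ge1}\frac{|B_{2i}|\,z^i}{2^i\,i\,(2i)!}=\Lambda(z).$$
This agrees with the bouquet coefficient in [JW2, Proposition 25]. ∎

We record three analytic facts.

* In one variable, $\nu[F]$ determines $F$, and is a polynomial only if $F$ is.
* $L$ is entire. If $F$ is a polynomial times the exponential of a polynomial, in one variable, then $\nu[F]$ is entire of order less than 1, because $\nu_a\le1/a!$. By Hadamard's theorem, such a function with value 1 at the origin is determined by its zeros.
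* (Lagrange inversion.) If $B(0)=1$ and $G(z)=\sum_b z^b\,[u^b]AB^{-b}$, then
$$G(z(u))\,z'(u)=A(u)B(u),\qquad z(u)=uB(u).\tag{4}$$

## 3. Passing to a valued field

Fix $k\ge2$ and put $c=k+1$.

In a stable graph with one leg, call the vertex carrying the leg the *hub*. The *lobes* are the connected components left when the hub point and the leg are removed from the topological graph. For example, a loop at the hub is a lobe.

A *pattern* is a decorated graph with exactly one lobe, no $\kappa$ at the hub, no $\psi$ at the leg, and unspecified hub genus. It defines a class on each $\overline M_{g,1}$, which is zero if no hub genus fits. Let $\mathcal P$ consist of the patterns of degree at most $k$, together with $\kappa_1,\dots,\kappa_k$.

**Lemma 5.** Every tautological class of degree at most $k$ on $\overline M_{g,1}$ is a polynomial in $\psi_1$ and the classes in $\mathcal P$.

*Proof.* By additivity of the $\kappa$ classes, it suffices to treat decorated graphs with no $\kappa$ at the hub and no $\psi$ at the leg. Multiply the patterns given by the lobes of such a graph. In each term of the product, the edges of each pattern lie in one lobe. So the product is a positive multiple of the given class, plus classes of the same kind with fewer lobes. Induct on the number of lobes. ∎

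By [H, L, MW], there is $g_1\ge2$ such that $H^{\le 2k}(M_{\gamma,n})$ is spanned by monomials in $\kappa$ and $\psi$ classes for all $\gamma\ge g_1$ and all $n$. Call a graph *good* if each vertex has genus 0, genus at least $g_1$, or type $(1,1)$. Let $U_g\subset\overline M_{g,1}$ be the open locus where every contraction of the dual graph with at most $k$ edges is good.

**Lemma 6.** For $i\le2k$, every class in $H^i(\overline M_{g,1})$ agrees on $U_g$ with a tautological class.

*Proof.* Suppose the class vanishes on the part of $U_g$ with fewer than $j$ nodes, where $0\le j\le k$. On the part with at most $j$ nodes, it is a Gysin image from the open strata with $j$ nodes. By strictness of weights, we may take the preimage in $W_{i-2j}H^{i-2j}$.

For $M_{0,n}$ and $M_{1,1}$, the lowest weight cohomology is just $H^0$. Since the graphs are good, the preimage is a polynomial in $\kappa$ and $\psi$ classes. Subtract the corresponding decorated strata and continue. Strata with more than $k$ nodes do not contribute in degree $i$. ∎

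Introduce indeterminates $v_P$ of degree $\deg P$, and put $v=\sum_{P\in\mathcal P}v_PP$. For $n\ge1$, map $\overline M_{\gamma,n}$ to some $\overline M_{g,1}$ by attaching all $n$ markings to a fixed smooth hub of genus $g_1$. Let $U_{\gamma,n}$ be the preimage of $U_g$, and let $v_{\gamma,n}$ be the pull-back of $v$. Only finitely many patterns contribute to $v_{\gamma,n}$, and the result does not depend on the genus of the hub.

A *piece* of type $(\gamma,n)$ and dimension $d$ is a class $\beta\in H_{2d}(U_{\gamma,n})$. Put
$$Z_\beta=\int_\beta\exp(v_{\gamma,n}).$$
This is a weighted homogeneous polynomial of degree $d$ in the $v_P$.

**From now on we assume, for a contradiction, that $\lambda_g\in S_k(\overline M_{g,1})$ for infinitely many $g$.**

**Proposition 7.** There are an algebraically closed field $K_0$, a valuation ring $(\mathcal O_0,\mathfrak m_0)$ of $K_0$ containing $\mathbb C$ and with residue field $\mathbb C$, and values $v_P\in K_0$ such that, for all pieces:

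(i) $Z_\beta\in\int_\beta\lambda_\gamma+\mathfrak m_0$ if $n=1$ and $d=\gamma$;

(ii) $Z_\beta\in\mathfrak m_0$ if $n\ge2$ and $d\ge\gamma+(1-1/c)(n-1)$.

Moreover, we can arrange that $v_{1,1}=\lambda_1$.

*Proof.* We turn each such piece into a *block* that can be attached to a fixed rational hub.

In case (i), attach the piece at its marking. Give this block the polynomial $Z_\beta$ and the number $\int_\beta\lambda_\gamma$.

In case (ii), take $c$ copies of the piece and $n-1$ fixed $c$-pointed rational curves, called *connectors*. Attach the first marking of each copy to the hub, and its other markings to the respective connectors. This adds genus $c\gamma+(c-1)(n-1)\le cd$. Attach fixed elliptic tails to the hub until the added genus is $cd$. Give this block the polynomial $Z_\beta^{\,c}$ and the number $0$.

Each block adds as much genus as dimension. Each connector is joined to the hub by $k+1$ edge-disjoint paths, so it merges with the hub in every contraction with at most $k$ edges. Since a pattern has only one lobe, $v$ is additive over the pieces. Thus, on a product of blocks, the integral of $e^v$ is the product of their polynomials. The integral of the top Hodge class is the product of their numbers, because that class vanishes when the graph has a cycle.

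Consider a polynomial relation among the block polynomials. We may assume it is weighted homogeneous, say of degree $d$. Choose $g\ge d+g_1+k$ with $\lambda_g\in S_k(\overline M_{g,1})$. Realize each monomial of the relation as a product of blocks, and attach $g-d$ further elliptic tails with class $[\overline M_{1,1}]$.

This gives $\alpha\in H_{2g}(U_g)$ that is annihilated by $\psi_1$ and satisfies $\int_\alpha e^v=0$ identically. By Lemmas 5 and 6, $\alpha$ pairs to zero with $S_k$. Hence $\int_\alpha\lambda_g=0$, which says that the block numbers satisfy the same relation.

So sending block polynomials to block numbers defines a $\mathbb C$-algebra homomorphism from a subring of $\mathbb C[v_P]$ to $\mathbb C$. By Chevalley's extension theorem [AM, Theorem 5.21], it extends to a valuation ring of $K_0=\overline{\mathbb C(v_P)}$. This gives (i) and (ii).

Finally, $v_{1,1}=\tau\lambda_1$ with $\tau\in1+\mathfrak m_0$. Replace each $v_P$ by $\tau^{-\deg P}v_P$. ∎

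## 4. Highly connected curves

Let $W_{\gamma,n}\subset\overline M_{\gamma,n}$ be the open locus where the dual graph stays connected after deleting at most $k$ edges. A *$W$-space of type $(h,n)$* is a product
$$W_{h-r,\,n+r}\times(\overline M_{1,1})^r.$$
It maps to $\overline M_{h,n}$ by attaching $r$ elliptic tails. We call the curve in the first factor the *main part*, and its first marking the *root*.

Let $y$ be the $\psi$ class at the root. Let $\lambda^{(i)}$ be $\lambda_1$ of the $i$-th tail, and let $\psi^{(i)}$ be the $\psi$ class of the main part at that tail. Put $\eta=\sum_i\lambda^{(i)}$. Let $X$ be the following finite list of classes:

* $\kappa_1,\dots,\kappa_k$ of the main part;
* $D(f)$ of the main part, for $f$ in a rational homogeneous basis of the symmetric polynomials of degree at most $k$ divisible by $\psi+\psi'$;
* $p_a=\sum_i(\psi^{(i)})^a$ for $1\le a\le k$;
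* $q_a=\sum_i\lambda^{(i)}(\psi^{(i)})^a$ for $1\le a\le k-1$.

We also regard $y,X,\eta$ as formal graded variables, and write $|\mu|$ for the degree of a monomial $\mu$. A linear form in $X$ is given by four polynomials $(t,f,p,q)$ without constant terms:
$$s\cdot X=\kappa(t)+D(f)+\sum_ip(\psi^{(i)})+\sum_i\lambda^{(i)}q(\psi^{(i)}).$$

The next result says that these classes are independent almost up to degree $h$.

**Proposition 8.** For each $\delta>0$ there is $C$ with the following property. Let $\mu$ be a monomial in $y,X$. Let $m\ge0$, $n\ge1$ and
$$h\ge m+(1+\delta)|\mu|+C .$$
Then the functional "coefficient of $\mu\eta^m$" on $\mathbb C[y,X,\eta]$ is a linear combination of integrals over homology classes of dimension $|\mu|+m$ on $W$-spaces of type $(h,n)$. These classes can be chosen to be annihilated by $\psi_2,\dots,\psi_n$.

*Proof.* Start with a fixed smooth rational curve, the *center*. A *core* is an irreducible curve, varying with the class $\varepsilon$, that is joined to the center by at least $c$ nodes. An *attachment* is a configuration of cores, possibly joined to each other, and of elliptic tails on the cores or the center. Each tail is either fixed or varies with class $[\overline M_{1,1}]$. We also allow cap products with monomials in $X,\eta$. All the resulting curves lie in $W$-spaces.

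An attachment $\alpha$ adds some genus $g(\alpha)$ and has some dimension $d(\alpha)$. Put
$$T_\alpha=\int_\alpha\exp(s_\eta\eta+s\cdot X)\in\mathbb C[s_\eta,s].$$
Placing attachments side by side multiplies these polynomials, and cap products differentiate them. So their span $\mathcal T$ is a graded subalgebra closed under derivatives. Call $\alpha$ *efficient* if $d(\alpha)>0$ and $g(\alpha)\le(1+\delta)d(\alpha)$.

*Claim: the origin is the only common zero of the efficient $T_\alpha$.*

Take a common zero. A varying tail on the center gives $s_\eta=0$.

A single core of genus $b$, attached by $a\in\{c,c+1\}$ nodes, is efficient for large $b$. By (2), its value is $[u^b]e^LN^{2-2b-a}M^a$, where $M=\nu[e^{f(\psi,0)}]$. By (4), there are polynomials $P_a$ with $P_a(0)=1$ and
$$P_a(z)\,z'=e^LN^4(M/N)^a,\qquad z=uN^2 .$$
In particular, $M/N=P_{c+1}(z)/P_c(z)$. At a zero of $N$ of order $l$, we would therefore have $M/N=1$. The two sides above would then vanish to orders $2l-1$ and $4l$, which is impossible. Hence $N=1$, so $t=0$ and $z=u$.

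Now $M$ is rational and entire, hence a polynomial. This forces $f(\psi,0)=0$ and $M=1$. Then $e^L=P_c$, so $L=0$.

Three more families finish the proof of the claim.

* Two cores of genera $b,b'$ joined by one node have value $\nu_b\nu_{b'}[\psi^b\psi'^{\,b'}]e^f$. This vanishes for large $b+b'$, so $f=0$.
* A core with one fixed tail has value $\nu_b[\psi^b]e^p$. This vanishes for large $b$, so $p=0$.
* A core with $r$ varying tails has value $24^{-r}[u^b]\nu[q]^r$. If $q\ne0$, this is nonzero for $b=r\deg q$, and the attachment is efficient for large $r$. So $q=0$.

*Next, $\mathcal T=\mathbb C[s_\eta,s]$.* Let $V$ be the common kernel of the linear forms in $\mathcal T$. Every polynomial invariant under translation by $V$ lies in $\mathcal T$. Suppose some $T\in\mathcal T$ is not invariant, and choose it of least ordinary degree. Its derivatives are invariant, so $T$ is a linear form plus an invariant polynomial. That linear form then lies in $\mathcal T$ and is invariant, a contradiction. Thus all of $\mathcal T$ is invariant, and the claim gives $V=0$.

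By the claim and the Nullstellensatz, $\mathbb C[s_\eta,s]$ is a finite module over the algebra generated by the efficient $T_\alpha$. Its finitely many homogeneous module generators lie in $\mathcal T$. So there is $C_0$ such that every homogeneous polynomial of degree $d$ is a combination of $T_\alpha$ with $d(\alpha)=d$ and $g(\alpha)\le(1+\delta)d+C_0$.

To include $y$, put the root on a core of genus $j$ attached by $c$ nodes, and add $s_yy$ to the exponent. This core adds genus $j+c-1$. Its polynomial is $\nu_js_y^j/j!$ plus lower powers of $s_y$. These polynomials form a homogeneous basis of $\mathbb C[s_y,s_\eta,s]$ over $\mathbb C[s_\eta,s]$. Hence the monomial dual to $\mu$ is realized in genus at most $(1+\delta)|\mu|+C_0+c$.

Finally, add to the center $m$ varying tails, the markings $2,\dots,n$, and enough fixed tails to reach genus $h$. ∎

## 5. The shape of $v$ on a tail of large genus

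**Lemma 9.** There are a linear form $s\cdot X$ over $K_0$, with data $(t,f,p,q)$, and, for each $h\ge g_1+k$, a polynomial $R_h\in K_0[x,y,X,\eta]$ of degree at most $k$ and divisible by $x+y$, with the following properties. Put
$$Q_h=\eta+s\cdot X+R_h,\qquad Q'=\eta+s\cdot X+f(x,y).$$

(a) Every $W$-space of type $(h,1)$ maps into $U_{h,1}$, and $v_{h,1}$ restricts to $Q_h|_{x=0}$.

(b) Let $n\in\{1,c+1\}$. Glue the root of a $W$-space of type $(h,n)$ to the marking $0$ of $\overline M_{0,\ell+1}$, and put $x=\psi_0$. The product maps into $U_{h,\ell+n-1}$. Work modulo the annihilator of $x^k$ and the classes $\psi_2,\dots,\psi_n$ of the $W$-space. Then $v_{h,\ell+n-1}$ restricts to
$$w_\ell+Q_h\quad(n=1),\qquad w_\ell+Q'\quad(n=c+1).$$
Here $w_\ell$ is a class on $\overline M_{0,\ell+1}$ without constant term, independent of $h$ and of the $W$-space.

*Proof.* In a contraction with at most $k$ edges, the main part lies in one vertex, of genus at least $h-k$. Every other vertex apart from the hub is rational or of type $(1,1)$. This gives the statements about $U$.

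The pull-back of a pattern is a sum over degenerations, each with a set $A$ of at most $k$ edges containing all the new edges. Contracting the edges outside $A$ gives the pattern. Each old edge in $A$ contributes an excess factor $-\psi-\psi'$.

Consider first the terms in which $A$ consists of internal edges of the $W$-space curve and the main part merges with the hub. The pattern is then a loop or a possibly nodal elliptic tail. A loop gives some $D(f)$ plus a multiple of $\eta$. A tail gives sums of terms
$$-\sum_i(\psi^{(i)}+\lambda^{(i)})(\psi^{(i)})^a(\lambda^{(i)})^b,\qquad b\in\{0,1\}.$$
These, and the contributions of the $\kappa_j$, are linear forms in $X,\eta$ that do not depend on the $W$-space. Their total contribution to $v$ is $\eta+s\cdot X$. The coefficient of $\eta$ is 1 because $v_{1,1}=\lambda_1$.

The same computation shows that each class of $\mathcal P$ on $\overline M_{h,1}$ restricts to a fixed linear form in $X,\eta$. By Lemma 5, each tautological class of degree at most $k$ on $\overline M_{h,1}$ therefore restricts to one polynomial in $y,X,\eta$, valid on all $W$-spaces of type $(h,1)$.

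Now suppose $n=1$ and the root is attached to the hub at a point with cotangent class $x$. If $A$ contains the root edge, the term is $(x+y)x^a$ times a tautological class on $\overline M_{h,1}$. These terms define $R_h$. A fixed hub has $x=0$, which proves (a).

For (b), consider the rational component carrying the marking $0$. If it has at most $k+2$ special points, then $x^k$ kills the term. Otherwise it has an edge that is neither the root edge nor in $A$, and this edge joins it to the hub.

As a pattern has one lobe, $A$ then lies entirely on the rational side, or entirely on the $W$ side, where we include the root edge. Terms of the first kind, with the $\kappa$ classes of $\overline M_{0,\ell+1}$, give $w_\ell$. Terms of the second kind give $Q_h$ if $n=1$. If $n=c+1$, the main part always merges with the hub, so the root edge occurs only as a loop and contributes $f(x,y)$. ∎

### The leading term

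We let $h\to\infty$ along a nonprincipal ultrafilter. Let $(K,\mathcal O,\mathfrak m)$ be the ultrapower of $(K_0,\mathcal O_0,\mathfrak m_0)$, and write its valuation as $|\cdot|$. The field $K$ is algebraically closed. Its residue field $\mathbb F$ is the ultrapower of $\mathbb C$. The sequence $(h)$ defines an element $\mathbf h\in\mathbb F$ that is transcendental over $\mathbb C$. The $Q_h$ have bounded degree, so they define a polynomial $Q\in K[x,y,X,\eta]$.

Give $\eta$ *weight* 0 and $q_a$ weight $a$. Give every other variable weight equal to its degree. All monomials of $Q-\eta$ have positive weight. Rescale each variable of weight $w$ by $\rho^{w}$, where $\rho\ne0$ is chosen as follows.

* If all coefficients of $Q$ lie in $\mathcal O$, take $\rho=1$.
* Otherwise take $\rho\in\mathfrak m$ such that all rescaled coefficients lie in $\mathcal O$ and some coefficient of positive weight is a unit. If $|\rho|\in|K_0^\times|$, choose $\rho\in K_0$.

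The rescaled $Q'$ also has coefficients in $\mathcal O$, since $D(f)$ and $f(x,y)$ have the same weight for homogeneous $f$. Let $\bar Q$ and $\bar Q'$ be the reductions of the rescaled polynomials. **If $\rho\in\mathfrak m$, then $\bar Q\ne\eta$.**

**Proposition 10.** The difference $\bar Q-\bar Q|_{x=0}$ is a polynomial in $x$ alone. The same holds for $\bar Q'$.

*Proof.* We treat $Q$, using $n=1$ in Lemma 9(b). The proof for $Q'$ is identical with $n=c+1$.

*Step 1: a range of vanishing coefficients.* Fix a large integer $J$, independent of $h$. Put $\ell=J+k+2$ and $I=\lfloor J/(4c)\rfloor$. Define
$$A(x)=\sum_{j=0}^Jx^j\int_{\overline M_{0,\ell+1}}\psi_0^{\,k+J-j}\,e^{w_\ell}\ \in K_0[x].$$
Then $A(0)=1$, and $A$ does not depend on $h$.

Let $\beta$ be a class of dimension $h-i$ as in Proposition 8. The piece
$$\big(\psi_0^{\,k+J-j}\cap[\overline M_{0,\ell+1}]\big)\times\beta$$
has genus $h$, dimension $h+j-i$, and at most $\ell+c$ markings. By Lemma 9(b), its polynomial $Z$ equals $[x^j]\big(A(x)\int_\beta e^{Q_h}\big)$.

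Consider the range
$$J-I\le j\le J,\qquad I\le i\le2I,\qquad|\mu|\le kJ,\tag{5}$$
where $\mu$ is a monomial in $y,X$. Here $j-i\ge(1-\frac3{4c})J$, so Proposition 7(ii) applies when $J$ is large.

Take $\delta=1/(8kc)$ in Proposition 8. For large $J$ we have $i\ge\delta|\mu|+C$ throughout (5). Consequently, for all large $h$,
$$[x^j\mu\,\eta^{\,h-|\mu|-i}]\ A\,e^{Q_h}\in\mathfrak m_0.\tag{6}$$

Divide $A(\rho x)$ by a coefficient $a_0$ of largest absolute value, and reduce. This gives a nonzero polynomial $\bar A$ of degree at most $J$. Note that $|a_0|\ge1$.

We claim that $\bar A\in\mathbb C[x]$. This is clear if $\rho\in K_0$. Otherwise $|\rho|$ lies outside the divisible group $|K_0^\times|$. The nonzero coefficients of $A(\rho x)$ then have distinct absolute values, so $\bar A$ is a power of $x$.

Let $(m)_b=m(m-1)\cdots(m-b+1)$, so that $m!\,[\eta^m](\eta^be^\eta)=(m)_b$. The expression
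$$[x^j\mu]\ \bar A\,e^{\bar Q-\eta}$$
is a polynomial in $\eta$ of degree at most $k(j+|\mu|)$. Replace each $\eta^b$ in it by $(m)_b$, and call the result $\varphi_{j,\mu}(m)\in\mathbb F[m]$.

Multiply (6) by $(h-|\mu|-i)!$ and pass to $K$. Then multiply by $\rho^{\,j+\mathrm{wt}\,\mu}/a_0\in\mathcal O$ and reduce. We obtain
$$\varphi_{j,\mu}(\mathbf h-|\mu|-i)=0\quad\text{throughout (5)}.\tag{7}$$

*Step 2: differentiating in the genus.* We raise the multiplicity of these zeros by differentiating in a parameter, in the spirit of [EKL]. Choose a $\mathbb C$-linear derivation $\partial$ of $\mathbb F$ with $\partial\mathbf h=1$, and apply it to coefficients.

Write $\bar Q=\sum\gamma_{a,\mu',b}\,x^a\mu'\eta^b$. Since $\partial\bar A=0$,
$$(\partial\varphi_{j,\mu})(m)=\sum_{a,\ b,\ \mu'\mid\mu}(\partial\gamma_{a,\mu',b})\,(m)_b\;\varphi_{j-a,\,\mu/\mu'}(m-b).\tag{8}$$

We claim that $\varphi_{j,\mu}$ vanishes to order greater than $l$ at $m_0=\mathbf h-|\mu|-i$ whenever
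$$J-I+kl\le j\le J,\qquad I\le i\le2I-kl,\qquad|\mu|\le kJ .$$
The case $l=0$ is (7).

Assume the claim for $l$, and take $(j,i,\mu)$ in the range for $l+1$. In (8) we have $a\le k$, $|\mu'|+b\le k$, and
$$m_0-b=\mathbf h-|\mu/\mu'|-(i+|\mu'|+b).$$
So both $\varphi_{j,\mu}$ and $\partial\varphi_{j,\mu}$ are divisible by $(m-m_0)^{l+1}$. Write $\varphi_{j,\mu}=(m-m_0)^{l+1}\sigma$. Since $\partial m_0=1$,
$$\partial\varphi_{j,\mu}\equiv-(l+1)(m-m_0)^l\sigma\pmod{(m-m_0)^{l+1}}.$$
Hence $\sigma(m_0)=0$, which proves the claim.

Take $l=\lfloor I/(2k)\rfloor$. For $J-I/2\le j\le J$ and $|\mu|\le kJ$, the polynomial $\varphi_{j,\mu}$ now has at least $I^2/(4k)$ zeros, counted with multiplicity. Its degree is at most $k(k+1)J$. For large $J$ it is therefore zero. The $(m)_b$ are linearly independent, so $[x^j\mu]\,\bar Ae^{\bar Q-\eta}=0$ in this range.

*Step 3: conclusion.* Write $\bar Q=Q_0+Q_+$ with $Q_0=\bar Q|_{x=0}$, and put $B_j=[x^j]\,\bar Ae^{Q_+}$. This is a polynomial in $y,X,\eta$ of degree at most $kj$. The series $e^{Q_0-\eta}$ is a unit of $\mathbb F[\eta][[y,X]]$, so Step 2 gives
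$$B_j=0\qquad(J-I/2\le j\le J).$$
Let $o\le J$ be the order of vanishing of $\bar A$ at $0$. Since $B_o\ne0$, we have $o<J-I/2$.

Suppose $Q_+$ involves a variable other than $x$. Among its monomials, let $\theta>0$ be the largest ratio of the degree in $y,X,\eta$ to the degree in $x$. Let $Q_\theta$ be the sum of the terms attaining this ratio.

The part of $B_j$ of degree $\theta(j-o)$ is a nonzero constant times $[x^{j-o}]e^{Q_\theta}$. So at least $k$ consecutive coefficients of $e^{Q_\theta}$ vanish. The equation $\frac{d}{dx}e^{Q_\theta}=\frac{dQ_\theta}{dx}e^{Q_\theta}$ then forces all later coefficients to vanish. But the exponential of a nonconstant polynomial is not a polynomial. ∎

From now on, $(t,f,p,q)$ denote the rescaled and reduced data. The reductions of $R_h$ and of $f(x,y)$ vanish at $x=-y$. So Proposition 10 gives
$$\bar Q=\eta+s\cdot X+r(y)-r(-x),\qquad f(\psi,\psi')=r_1(\psi)+r_1(\psi'),\tag{9}$$
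for polynomials $r$ and $r_1$, with $r(0)=0$ and $r_1$ odd.

## 6. Proof of Theorem 1

For $b\ge0$ and $m\ge2$, let $\beta_{b,m}=\varepsilon_{b,m+1}\times[\overline M_{1,1}]^m$. This is a class of dimension $b+m$ on a $W$-space of type $(b+m,1)$. By (3),
$$24^m\int_{\beta_{b,m}}\lambda_{b+m}=[z^b]\Lambda(z).$$
Put $\Phi_b(P,m)=24^m\int_{\beta_{b,m}}e^P$. Formula (2) gives
$$\Phi_b\big(s_\eta\eta+s\cdot X+r(y),\,m\big)=[u^b]\ e^LN^{1-2b-m}\,\nu[e^r]\,\nu[(s_\eta+q)e^p]^m.\tag{10}$$

Differentiate (10) at $s_\eta=1$, $s=0$, $r=0$. This shows that $24^m\int_{\beta_{b,m}}\mu\eta^ae^\eta$ is a polynomial in $m$ over $\mathbb Q$, and that it vanishes unless $\mu$ has weight $b$.

Thus, when all monomials of $P-\eta$ have positive weight, $\Phi_b(P,m)$ is a polynomial over $\mathbb Q$ in $m$ and the coefficients of $P$. It is homogeneous of weight $b$ in those coefficients. At $s_\eta=1$, equation (10) is an identity of polynomials in $m$.

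Apply Proposition 7(i) to $\beta_{b,h-b}$, using Lemma 9(a). Pass to $K$, multiply by $\rho^b$, and reduce. We get
$$G(z):=\sum_{b\ge0}\Phi_b(\bar Q|_{x=0},\,\mathbf h-b)\,z^b=
\begin{cases}\Lambda(z)&\text{if }\rho=1,\\ 1&\text{if }\rho\in\mathfrak m.\end{cases}$$

Embed in $\mathbb C$ the field generated over $\mathbb Q$ by $\mathbf h$ and the coefficients of $\bar Q$. The image of $\mathbf h$ is irrational. Put $N_0=\nu[e^r]$ and $Y=\nu[(1+q)e^p]$. By (9), (10) and (4), near $u=0$,
$$G(z(u))\,z'(u)=e^LN_0N^2Y\,(Y/N)^{\mathbf h},\qquad z(u)=uNY .$$

In both cases $G$ is meromorphic on $\mathbb C$. Hence $(Y/N)^{\mathbf h}$ extends meromorphically to $\mathbb C$, and its logarithmic derivative has integer residues. Since $\mathbf h$ is irrational, $Y/N$ has no zeros or poles. Both $Y$ and $N$ have order less than 1 and value 1 at the origin, so $Y=N$. Therefore
$$G(z(u))\,z'(u)=e^LN_0N^3,\qquad z(u)=uN^2.\tag{11}$$

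**Case $\rho=1$.** The function $G=\Lambda$ has double poles at $8\pi^2j^2$ for $j\ge1$. By Picard's theorem, the nonconstant entire function $z(u)$ takes one of these values, say with multiplicity $l$. At that point the left side of (11) has a pole of order $l+1$. The right side is entire, a contradiction.

**Case $\rho\in\mathfrak m$.** Now $z'=e^LN_0N^3$. At a zero of $N$ of order $l$, the left side would vanish to order $2l-1$ and the right side to order at least $3l$. So $N$ has no zeros, and $N=Y=1$. This gives $t=0$ and $(1+q)e^p=1$, hence $p=q=0$.

Next, $e^LN_0=1$, so $N_0$ has no zeros. Hence $N_0=1$, $r=0$ and $L=0$.

Suppose $r_1\ne0$, with lowest term $a\psi^{n+1}$, where $n$ is even. Then
$$[u^{n+1}]L=-\frac a2\sum_{i=0}^n(-1)^i\nu_i\nu_{n-i}=-\frac{a}{2\cdot8^n(n+1)(2n+1)!!}\ne0 .$$
The sum telescopes because $8^n(2n+2)\nu_i\nu_{n-i}=\tau_i+\tau_{i+1}$, where $\tau_i=1/\big((2i-1)!!\,(2n-2i+1)!!\big)$. This contradicts $L=0$.

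Thus $f=0$, and (9) gives $\bar Q=\eta$. This contradicts the choice of $\rho$.

Both cases are impossible, so the assumption made in §3 is false. There is therefore $g_0(k)$ such that $\lambda_j\notin S_k(\overline M_{j,1})$ for all $j\ge g_0(k)$. The case $k=1$ follows from $k=2$.

For $g\ge j$ and any $n$, define a map $\overline M_{j,1}\to\overline M_{g,n}$ by attaching a fixed $(n+3)$-pointed curve of genus $g-j$ and then forgetting two markings. Pull-back preserves $S_k$ and sends $\lambda_j$ to $\lambda_j$. This proves the first assertion.

For $j=g$, Pixton's formula [JPPZ] shows that the same map pulls $\mathrm{DR}_g(A)$ back to $\mathrm{DR}_g(0)=(-1)^g\lambda_g$. This proves the second assertion. Conjecture B follows by applying the cycle map. Conjecture A follows because $\overline Z_g$ pulls back to $(-1)^g\lambda_g$. ∎
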